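\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Q{{\bf Q}}
\def\Z{{\bf Z}}
\def\C{{\bf C}}
\def\R{{\bf R}}
\def\A{{\bf A}}
\def\Qbar{\overline{\bf Q}}
\def\G{\mathbf{G}}
\def\H{\mathbf{H}}
\def\O{\mathrm{O}}
\def\GSp{\mathrm{GSp}}
\def\Sp{\mathrm{Sp}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\Sh{\mathrm{Sh}}
\def\Spin{\mathrm{Spin}}
\def\Std{\mathrm{Std}}
\def\Sym{\mathrm{Sym}}
\def\diag{\mathrm{diag}}
\def\ind{\mathrm{ind}}
\def\Sc{\mathcal{S}}

\title[Arithmetic Fourier coefficients and Beilinson's formula]{Arithmetic Fourier coefficients and Beilinson's formula for Siegel sixfolds}
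\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to algebraic numbers, the Beilinson regulators of the Eisenstein classes on Siegel sixfolds. Consider a tempered cuspidal representation of $\mathrm{PGSp}_6$ of Hodge type $(3,3)$ and multiplicity one, which satisfies a necessary local condition and whose Spin $L$-function is regular at $s=1$. We show that the regulators of all the Eisenstein classes span a $\Qbar$-structure on its dual. We then express the noncritical value $L(1,\Spin)$ as the regulator times an explicit period, built from a critical standard $L$-value and the Petersson norm of a holomorphic form on $\O(6,2)$. When the representation has a Steinberg component, this reduces Beilinson's formula to one period relation, which Tate's conjecture predicts. The main tool is an algebraicity theorem for the Fourier coefficients of nonholomorphic cusp forms of type $(3,3)$.
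\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Beilinson's conjectures \cite{Be} make two predictions about a noncritical value of the $L$-function of a motive. The regulators of motivic classes should span a rational structure on Deligne cohomology, and the covolume of this structure should be the $L$-value divided by a period. When a regulator is computed by a Rankin--Selberg integral, one usually finds the $L$-value multiplied by a Fourier coefficient of a nonholomorphic cusp form. Neither prediction can be tested until the transcendental nature of this coefficient is understood. For $\GSp_4$ it is the occult period of Harris (cf. \cite{H3}, \cite{Le}).

For $\G=\GSp_6$, Burgos Gil, Cauchi, Lemma and Rodrigues Jacinto \cite{BCLR} construct classes in $H^7_{\mathcal M}(\Sh_\G,\Qbar(4))$, indexed by real \'etale quadratic algebras and modular units. Using \cite{PS}, they write the regulator of each class in terms of the Spin $L$-function and an integral, over the bad places and infinity, of a Fourier coefficient of type $(4\,2)$. They leave this integral undetermined. Since the model of type $(4\,2)$ is not unique, even its nonvanishing would not exclude that different classes have $\Qbar$-linearly independent regulators.

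In this article we determine all these regulators up to algebraic factors. We fix $\Qbar\subset\C$ and write $x\sim y$ when $x\in\Qbar^\times y$.

\subsection{Algebraicity of Fourier coefficients}

Let $\Pi$ be a cuspidal automorphic representation of $\G(\A)$ with trivial central character. Let $N$ be the unipotent radical of the Klingen parabolic subgroup. We assume the following.
\begin{itemize}
\item[(DS)] $\Pi_\infty$ is the discrete series of Hodge type $(3,3)$ for the trivial local system.
\item[(T)] $\Pi$ is tempered at every place and has multiplicity one in the cuspidal spectrum.
\item[(G)] For each prime $p$, there is a nonzero linear form on $\Pi_p$ on which $N(\Q_p)$ acts by a nontrivial character.
\end{itemize}
By \cite{KS}, condition (T) follows from (DS) together with the usual hypothesis
\begin{itemize}
\item[(St)] Some $\Pi_p$ is a twist of the Steinberg representation.
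\end{itemize}
Condition (G) holds at $p$ whenever $\Pi_p$ is generic. If it fails, then all Fourier coefficients of type $(4\,2)$ of $\Pi$ vanish, and so do the regulators considered below.

We identify $\Pi_f$ with the space of forms in $\Pi$ whose archimedean component is a fixed vector of weight zero in the minimal $K_\infty$-type. The Fourier coefficients of type $(4\,2)$ of such a form turn out to be multiples of one explicit function on $\Sp_6(\R)$. We call the form \emph{arithmetic} if these multiples are algebraic (Definition \ref{DefArith}).

\begin{theorem}[Theorem \ref{TheoArith}]\label{IntroA}
The arithmetic forms are a $\G(\A_f)$-stable $\Qbar$-structure on $\Pi_f$. There are a quadratic space $V$ of signature $(6,2)$, with discriminant character $\eta$, and a holomorphic cusp form $f$ of weight $6$ on $\O(V)$, which has algebraic Fourier coefficients and corresponds to $\Pi$ under the theta correspondence, such that
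\[ \|\Psi\|^2\sim \pi^{-10}L(1,\Pi,\Std\otimes\eta)\,\|f\|^2 \]
for every nonzero arithmetic $\Psi$.
\end{theorem}

The norms are the classical ones, not divided by a volume. All $L$-functions are partial. The omitted Euler factors are nonzero algebraic numbers at $s=1$.

\subsection{Regulators and the value of the Spin \texorpdfstring{$L$}{L}-function}

Let $\mathcal E\subset H^7_{\mathcal M}(\Sh_\G,\Qbar(4))$ be the $\Qbar[\G(\A_f)]$-module generated by all the classes of \cite{BCLR}. Each $\Psi\in\Pi_f$ defines a harmonic form $\omega_\Psi$ of type $(3,3)$. For $\xi\in\mathcal E$, let $R(\xi)$ be the norm of the linear form $\omega_\Psi\mapsto\langle r_{\mathcal D}(\xi),\omega_\Psi\rangle$ with respect to the Poincar\'e pairing (Equation \eqref{DefR}). Our main result is the following.

\begin{theorem}[Theorem \ref{TheoMain}]\label{IntroB}
Suppose that $L(s,\Pi,\Spin)$ has no pole at $s=1$. Then
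\[ \langle r_{\mathcal D}(\xi),\omega_\Psi\rangle\in \pi^{-10}L(1,\Pi,\Spin)\,\Qbar \]
for every $\xi\in\mathcal E$ and every arithmetic $\Psi$. The image of $\mathcal E$ in $\Pi_f^\vee$ is a $\Qbar$-structure, and every $\xi$ with nonzero image satisfies
\[ L(1,\Pi,\Spin)\sim \pi^5\,L(1,\Pi,\Std\otimes\eta)^{1/2}\,\|f\|\cdot R(\xi). \]
\end{theorem}

Under (St), the motive $M$ of $\Pi_f$ has rank $8$, and its Hodge pieces of type $(k,6-k)$ for $k=4,5,6$ are lines. Let $\Omega_k$ be their quadratic periods. Up to $\Qbar^\times$, Beilinson's formula says that $L(1,\Pi,\Spin)^2\sim\pi^8\,\Omega_6\Omega_5\Omega_4\,R(\xi)^2$.

\begin{corollary}[Corollary \ref{CoroBeilinson}]\label{IntroC}
Assume moreover {\rm (St)}, and put $\Omega_f=\pi^6\|f\|^2$. Then
\[ L(1,\Pi,\Spin)^2\sim\pi^8\,\Omega_6\,\Omega_f\,R(\xi)^2. \]
Hence Beilinson's formula for $\mathcal E$ holds up to $\Qbar^\times$ if and only if $\Omega_4\Omega_5\sim\Omega_f$.
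\end{corollary}

For representations of type $G_2$ the periods can be eliminated.

\begin{corollary}[Corollary \ref{CoroG2}]
Assume {\rm (St)} and that $L(s,\Pi,\Spin)=\zeta(s)L(s,\Pi,\Std)$. Let $\chi$ be an odd quadratic character. Then the nonzero regulators attached to $\Pi\otimes\chi$ satisfy
\[ R(\xi)\sim\pi\,\frac{L(1,\Pi,\Std\otimes\chi)}{L(1,\Pi,\Std)}. \]
Up to $\Qbar^\times$, Beilinson's formula for $\Pi\otimes\chi$ is equivalent to Deligne's conjecture for the critical value $L(1,\Pi,\Std)$ of the rank $7$ summand of $M$.
\end{corollary}

\begin{remark}\leavevmode
\begin{enumerate}
\item We do not prove the relation $\Omega_4\Omega_5\sim\Omega_f$. It involves only pure motives, and Remark \ref{RemTate} explains why Tate's conjecture predicts it. We also prove nothing about the integrality of the classes, or about motivic classes outside $\mathcal E$.
\item The proof evaluates the archimedean integral, which is the Gamma factor expected in \cite[Remark 5.19]{BCLR} and whose nonvanishing is a hypothesis in \cite{CLR}. It also shows that the global hypothesis on Fourier coefficients made in \cite{BCLR} follows from (G).
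\item We use Arthur's classification \cite{A} for $\Sp_6$, both directly and through \cite{CG} and \cite{KS}.
\end{enumerate}
\end{remark}

The proof starts from the fact that the discrete series of type $(3,3)$ is the theta lift of a \emph{holomorphic} discrete series of $\O(6,2)$. This is a special case of the results of \cite{Li} and \cite{Pa}. We show that the forms in $\Pi$ are lifts of holomorphic forms, and that their coefficients of type $(4\,2)$ are finite sums of holomorphic Fourier coefficients. Pollack \cite{Po} obtained quaternionic modular forms with algebraic coefficients by the same device (see also \cite{HMY}). The norm is given by the Rallis inner product formula, as in the work of Harris \cite{H2} on period relations. Finally, the ramified integrals are infinite sums in a nonunique model. We show that temperedness reduces their values at $s=1$ to finite sums.

\subsection{Organization of the article}
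Section \ref{SecTheta} constructs the form $f$ and compares Petersson norms. Section \ref{SecFourier} proves Theorem \ref{IntroA}. In Section \ref{SecIntegral} we evaluate the Rankin--Selberg integral for arbitrary algebraic data. Section \ref{SecReg} contains the applications to regulators.

\section{Theta lifts of holomorphic forms on \texorpdfstring{$\O(6,2)$}{O(6,2)}}\label{SecTheta}

In this section we realize the tempered cusp forms of type $(3,3)$ on $\Sp_6$ as theta lifts, and we compute their norms.

\subsection{Groups and measures}

We define $\G$ by the matrix $\left(\begin{smallmatrix}0&I_3\\-I_3&0\end{smallmatrix}\right)$ and put
\[ m(a)=\begin{pmatrix}a&\\&{}^ta^{-1}\end{pmatrix},\qquad n(b)=\begin{pmatrix}I_3&b\\&I_3\end{pmatrix},\qquad d(\nu)=\begin{pmatrix}I_3&\\&\nu I_3\end{pmatrix}. \]
We write $m(a_1,a_2,a_3)$ when $a$ is diagonal. The center of $\G$ is $Z_\G$. The center $Z$ of $N$ consists of the $n(b)$ with $b=\diag(*,0,0)$. Let $\sigma^{3,3}$ be the discrete series of $\Sp_6(\R)$ with Harish-Chandra parameter $(2,1,-3)$. Its minimal $K_\infty$-type has highest weight $(2,2,-4)$. The vectors of weight zero in this $K_\infty$-type form a line, and we fix a generator $v_0$. Condition (DS) says that $\Pi_\infty$ restricts to $\sigma^{3,3}\oplus\overline\sigma^{3,3}$.

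On totally disconnected groups we use Haar measures for which compact open subgroups have algebraic volume. On $\Sp_6(\R)$ we use the measure $\det(Y)^{-4}dXdY$ of the Siegel space and the probability measure of $K_\infty$. The Euler--Poincar\'e measure is an algebraic multiple of $\pi^{-6}$ times this measure. Hence $\Sp_6(\Q)\backslash\Sp_6(\A)$ has volume $\sim\pi^6$, and the discrete series with trivial infinitesimal character have formal degree $\sim\pi^{-6}$.

Coinvariants commute with extension of scalars. So a one-dimensional space of invariant multilinear or sesquilinear forms on smooth representations defined over $\Qbar$ is spanned by a form defined over $\Qbar$. In particular, all nonzero vectors in a $\Qbar$-structure of an irreducible admissible unitary representation have the same norm up to $\sim$.

\begin{lemma}\label{LemmaL}
Let $\sigma$ be a tempered cuspidal representation of $\Sp_6(\A)$ and let $\eta$ be a Dirichlet character. Then $L(s,\sigma,\Std\otimes\eta)$ is meromorphic and does not vanish at $s=1$, and it has a pole there for only finitely many $\eta$. The function $L(s,\Pi,\Spin)$ is also meromorphic and does not vanish at $s=1$.
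\end{lemma}

\begin{proof}
By \cite{A}, $\sigma$ transfers to $\GL_7$, and its Arthur parameter is generic since $\sigma$ is tempered. By \cite[Theorem 1.1]{CG}, $\Pi$ therefore has a weak Spin transfer to $\GL_8$. In both cases the Satake parameters are unitary, so the $L$-function is a product of $L$-functions of unitary cuspidal representations. We conclude by \cite{JS}.
\end{proof}

\subsection{Holomorphic forms and the theta kernel}

Let $V$ be a quadratic space over $\Q$ of signature $(6,2)$, with bilinear form $(\,,)$ and discriminant character $\eta$. Put $Q(x)=\frac12(x,x)$. Let $X_V$ be the space of lines spanned by the $w\in V_\C$ with $Q(w)=0$ and $(w,\overline w)<0$. Choose isotropic $e,e'\in V$ with $(e,e')=1$, and let $V_0=\langle e,e'\rangle^\perp$. The points of $X_V$ are represented by
\[ w(z)=z+e'-Q(z)e,\qquad z=X+iY\in V_{0,\C},\qquad q(Y):=-Q(Y)>0. \]
We have $(w(z),\overline{w(z)})=-4q(Y)$. The unipotent radical $N_V\cong V_0$ of the stabilizer of $e$ acts by translations in $z$. We use the measure $q(Y)^{-6}dXdY$, for which $\O(V)(\Q)\backslash\O(V)(\A)$ again has volume $\sim\pi^6$.

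A cusp form of weight $6$ is an $\O(V)(\Q)$-invariant function $f(w,h)$, where $h\in\O(V)(\A_f)$, which is holomorphic and homogeneous of degree $-6$ in $w$, has finite level and is cuspidal. On each component of $X_V$ it has an expansion
\[ f(w(z),h)=\sum_{\lambda\in V_0,\ Q(\lambda)<0,\ (\lambda,Y)>0}c(\lambda,h)\,e^{2\pi i(\lambda,z)}. \]
We call $f$ arithmetic if all $c(\lambda,h)$ are algebraic. By the $q$-expansion principle \cite{H1}, the arithmetic forms are an $\O(V)(\A_f)$-stable $\Qbar$-structure on the space of cusp forms. Fix an algebraic base point $w_0$. Cusp forms of weight $6$ then correspond to the lowest weight vector $\phi_0$ of a holomorphic discrete series $\Delta$ of $\O(6,2)$, whose infinitesimal character is $(3,2,1,0)$.

Let $\psi$ be the character of $\A/\Q$ with $\psi_\infty(x)=e^{2\pi ix}$. For $x\in V^3$ put $Q(x)=\frac12((x_i,x_j))_{i,j}$. The Weil representation on $\Sc(V(\A)^3)$ satisfies
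\[ n(b)\varphi(x)=\psi(\mathrm{tr}\,bQ(x))\varphi(x),\quad m(a)\varphi(x)=\eta(\det a)|\det a|^4\varphi(xa),\quad h\varphi(x)=\varphi(h^{-1}x). \]
We write $\Theta_\varphi(g,h)=\sum_{x\in V^3}(gh\varphi)(x)$, and we consider the archimedean Schwartz functions
\begin{equation}\label{DefPhi}
\varphi_w(x)=\prod_{i=1}^3(x_i,\overline w)^2\exp\Big(-\pi(x_i,x_i)+4\pi\frac{|(x_i,w)|^2}{(w,\overline w)}\Big).
\end{equation}
The exponential factor is the Gaussian attached to $w$. Its products with the polynomials of degree $6$ in the $(x_i,\overline w)$ span the $K_\infty$-type $\det^2\otimes\Sym^6(\C^3)^\vee$, of highest weight $(2,2,-4)$. The vector $\varphi_w$ has weight zero. We put $\varphi_\infty=\varphi_{w_0}$. It transforms under $\O(6)\times\mathrm{SO}(2)$ like $\phi_0$, and $\|\varphi_\infty\|^2\sim\pi^{-6}$. The theta lift of $f$ is
\[ \theta(f,\varphi_f)(g)=\int_{\O(V)(\Q)\backslash X_V\times\O(V)(\A_f)}\overline{f(w,h)}\sum_{x\in V^3}g(\varphi_w\otimes h\varphi_f)(x). \]

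\subsection{The archimedean correspondence}

\begin{lemma}\label{LemmaArch}
The $\sigma^{3,3}$-isotypic part of $L^2(V_\R^3)$ is $\sigma^{3,3}\otimes\Delta$. The projection of $\varphi_\infty$ to it is a multiple of $v_0\otimes\phi_0$, of squared norm $\|\varphi_\infty\|^2/56$.
\end{lemma}

\begin{proof}
Let $h\in\O(6,2)$ be the product of two commuting hyperbolic rotations of angles $t_1\geq t_2\geq0$, and put $c_i=\cosh t_i$. The normalized matrix coefficient of $\phi_0$ at $h$ is $((c_1+c_2)/2)^{-6}$.

Since $h$ commutes with $K_\infty$, the normalized coefficient of $\varphi_\infty$ does not change if we replace the polynomial in \eqref{DefPhi} by $(x_1,\overline w_0)^6$. On $\R^{1,1}$, consider the product of the Gaussian in the positive variable and the $k$-th normalized Hermite function in the negative variable. The coefficient between the $k$-th and the $l$-th of these functions is $\delta_{kl}(\cosh t)^{-k-1}$. By the binomial formula, the normalized coefficient of $\varphi_\infty$ is therefore
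\[ \Big(\frac{c_1^{-1}+c_2^{-1}}2\Big)^6(c_1c_2)^{-3}. \]
This is $O(e^{-3t_1-2t_2})$, so $\varphi_\infty$ generates a tempered representation of $\O(6,2)$ by \cite{CHH}. We may thus compute its projection to the $\Delta$-isotypic part by Schur orthogonality.

The Haar density is $(c_1^2-c_2^2)(\sinh t_1\sinh t_2)^4dt_1dt_2$. Put $A=\cosh^2\frac{t_1+t_2}2$ and $B=\cosh^2\frac{t_1-t_2}2$. The density becomes a multiple of $(A-B)^4dAdB$, while $c_1c_2=A+B-1$ and $(c_1+c_2)^2=4AB$. The squared norm of the projection, divided by $\|\varphi_\infty\|^2$, is
\[ \frac{\int_1^\infty\!\int_1^\infty(A+B-1)^{-9}(A-B)^4\,dAdB}{\int_1^\infty\!\int_1^\infty(AB)^{-6}(A-B)^4\,dAdB}=\frac{1/840}{1/15}=\frac1{56}. \]

In particular $\Delta$ occurs discretely. By \cite[Theorem 6.1]{Ho}, its isotypic part is $\sigma'\otimes\Delta$ with $\sigma'$ irreducible and unitary, and this is also the $\sigma'$-isotypic part. The representation $\sigma'$ has infinitesimal character $(3,2,1)$ by \cite{Pr}, and it contains the $K_\infty$-type $(2,2,-4)$. Hence $\sigma'=\sigma^{3,3}$ by \cite[Proposition 6.1]{VZ}. The types of $\varphi_\infty$ force its projection to be a multiple of $v_0\otimes\phi_0$.
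\end{proof}

\subsection{Global lifts and Petersson norms}\label{SubsecGlobal}

Let $\sigma$ be a tempered cuspidal representation of $\Sp_6(\A)$. Besides Howe duality (\cite{Ho}, \cite{GT}) and multiplicity one for $\Sp_6$ \cite{A}, we use three results.

\begin{enumerate}
\item[(a)] \emph{Conservation} \cite{SZ}. Over $\Q_p$ there are two Witt towers of even dimensional quadratic spaces with a given discriminant character. The dimensions in which $\sigma_p$ first occurs in them add up to $16$.
\item[(b)] \emph{Irreducibility} \cite{M}. For an even orthogonal and symplectic dual pair, if the lift of an irreducible cuspidal representation is nonzero and cuspidal, then it is irreducible and its lift back is the original representation.
\item[(c)] \emph{The Rallis inner product formula} \cite[Theorems 1.2 and 1.3]{GQT}. Let $V'$ have dimension $m\in\{8,10\}$ and character $\eta$, and suppose that $\sigma$ lifts to zero on the smaller members of its tower. For Tamagawa measures and factorizable data, the lift of $\Psi\in\sigma$ satisfies
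\[ \frac{\|\theta(\Psi,\varphi)\|^2}{\|\Psi\|^2}=\frac{L^S(\frac m2-3,\sigma,\Std\otimes\eta)}{L^S(\frac m2,\eta)\prod_{j=1}^3\zeta^S(m-2j)}\prod_{v\in S}Z_v,\qquad Z_v=\int_{\Sp_6(\Q_v)}\langle g\varphi_v,\varphi_v\rangle\frac{\overline{\langle g\Psi_v,\Psi_v\rangle}}{\|\Psi_v\|^2}\,dg. \]
The $Z_v$ converge absolutely because $\sigma$ is tempered. Suppose that all local lifts are nonzero, and that the $L$-value is finite and nonzero. If $m=8$, the lift to $\O(V')$ is nonzero. If $m=10$, the lift is nonzero for some space isometric to $V'$ at all finite places.
\end{enumerate}

We call an even quadratic character $\eta$ \emph{admissible} if it is ramified at an odd prime $\ell$ where $\sigma_\ell$ has an $\Sp_6(\Z_\ell)$-fixed vector, and if $L(s,\sigma,\Std\otimes\eta)$ is regular at $s=1$. Such characters exist by Lemma \ref{LemmaL}.

\begin{proposition}\label{PropNorm}
Suppose that $\sigma_\infty=\sigma^{3,3}$, identify $\sigma_f$ with $v_0\otimes\sigma_f$, and let $\eta$ be admissible. There are a space $V$ of signature $(6,2)$ and character $\eta$, and an irreducible space $\tau_f$ of cusp forms of weight $6$, with the following properties.
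\begin{enumerate}
\item The space $\tau_f$ is spanned by arithmetic forms.
\item The $\Qbar$-span $\sigma_f(\Qbar)$ of the $\theta(f,\varphi_f)$, with $f\in\tau_f$ arithmetic and $\varphi_f$ taking values in $\Qbar$, is a $\Qbar$-structure on $\sigma_f$.
\item For nonzero $\Psi\in\sigma_f(\Qbar)$ and nonzero arithmetic $f\in\tau_f$, we have
\[ \|\Psi\|^2\sim\pi^{-10}L(1,\sigma,\Std\otimes\eta)\|f\|^2. \]
\end{enumerate}
\end{proposition}

\begin{proof}
By (a), each $\sigma_p$ occurs for at least one space $V_p$ of dimension $8$ and character $\eta_p$. For almost all $p$ we can take the unimodular one. Let $c\in\Z_\ell^\times$ satisfy $\eta_\ell(c)=-1$. Scaling the quadratic form by $c$ exchanges the two towers at $\ell$, and it conjugates the Weil representation by $d(c)^{\pm1}$. This conjugation fixes the spherical representation $\sigma_\ell$. So $\sigma_\ell$ first occurs in dimension $8$ in both towers. We can therefore choose $V_\ell$ so that the $V_p$ and $\R^{6,2}$ are the completions of a space $V$ over $\Q$.

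The lifts of $\sigma$ to the smaller members of the tower of $V$ vanish, because they vanish at $\ell$. By (b) and (c), the lift $\tau$ of $\sigma$ to $\O(V)$ is nonzero, cuspidal and irreducible, and it lifts back to $\sigma$. By Lemma \ref{LemmaArch}, $\tau_\infty=\Delta$.

The $\tau_f$-isotypic space of cusp forms of weight $6$ is a sum of copies of $\tau_f$ defined over $\Qbar$. Let $\tau'$ be generated by such a copy which is not orthogonal to $\tau$. The lift of $\tau'$ to $\Sp_6$ is nonzero. It is cuspidal, since the Satake parameters of $\tau'$ are unitary, whereas those of a representation occurring with $\Sp_4$ contain $p^{\pm1}$. This lift is isomorphic to $\sigma$, hence equal to $\sigma$. By (b) we get $\tau'=\tau$, which proves (1).

Projecting $\Theta_{\varphi_\infty\otimes\varphi_f}$ to $\sigma$ in the first variable gives an equivariant map $\Sc(V(\A_f)^3)\to\sigma_f\otimes\tau_f$. It is nonzero by Lemma \ref{LemmaArch}, and unique up to a scalar by Howe duality. As $\sigma$ is cohomological, $\sigma_f$ has a model over $\Qbar$, and a multiple of this map is defined over $\Qbar$. This proves (2).

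For (3), fix an algebraic factorizable $\varphi_f$ with nonzero image. We compute the squared norm of the image in two ways, using orthogonal bases $(f_j)$ of $\tau_f$ and $(\Psi_i)$ of $\sigma_f$ taken in the $\Qbar$-structures:
\begin{equation}\label{EqTwoWays}
\sum_j\frac{\|\theta(f_j,\varphi_f)\|^2}{\|f_j\|^2}=\sum_i\frac{\|\theta(\Psi_i,\varphi_\infty\otimes\varphi_f)\|^2}{\|\Psi_i\|^2}.
\end{equation}
Both sums are finite, and the left side is $\sim\|\Psi\|^2/\|f\|^2$. We apply (c) to the right side.

Each $Z_p$ is algebraic. Indeed, it is a value, in the domain of absolute convergence, of a doubling zeta integral. This integral is a power series in $p^{-s}$ whose coefficients are integrals of $\Qbar$-valued locally constant functions over compact sets. It is also a rational function \cite{LR}, so it belongs to $\Qbar(p^{-s})$.

For the Tamagawa normalization, the formal degree of $\sigma^{3,3}$ is algebraic. So $Z_\infty\sim\|\varphi_\infty\|^2\sim\pi^{-6}$ by Lemma \ref{LemmaArch}. Since $\eta$ is even, $L(4,\eta)\zeta(6)\zeta(4)\zeta(2)\sim\pi^{16}$. Passing from the Tamagawa measures to ours multiplies \eqref{EqTwoWays} by the two volumes, whose product is $\sim\pi^{12}$. Hence the right side is $\sim\pi^{12-6-16}L(1,\sigma,\Std\otimes\eta)$.
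\end{proof}

\begin{remark}\label{RemHol}
Suppose instead that $\sigma_\infty$ is the holomorphic discrete series of weight $4$. The same proof applies with $V$ positive definite, $\varphi_\infty$ the Gaussian, and $\Qbar$-valued functions in place of arithmetic forms. The Gaussian generates $\sigma_\infty$, so $Z_\infty\sim1$, and the volume on the orthogonal side is $\sim1$. The lifts are classical theta series. So a nonzero Siegel form $f_{\rm hol}$ in $\sigma$ with algebraic Fourier coefficients satisfies
\[ \|f_{\rm hol}\|^2\sim\pi^{6-16}L(1,\sigma,\Std\otimes\eta). \]
\end{remark}

\section{Fourier coefficients of type \texorpdfstring{$(4\,2)$}{(4 2)}}\label{SecFourier}

We now compute the Fourier coefficients of the theta lifts, show that they do not all vanish, and deduce Theorem \ref{IntroA}.

\subsection{The archimedean function}

Let $u\in\GL_3$ be the matrix with first row $(1,u_2,u_3)$ whose other rows are those of the identity. The products $m(u)n(b)$ form a unipotent group $U_P\supset N$. For a symmetric matrix $T=(t_{ij})_{2\leq i,j\leq3}$ over $\Q$, we put
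\[ \chi_T(m(u)n(b))=\psi\Big(u_2+\sum_{i,j}t_{ij}b_{ij}\Big),\qquad \Psi_T(g)=\int_{U_P(\Q)\backslash U_P(\A)}\Psi(yg)\overline{\chi_T(y)}\,dy. \]
This coefficient has type $(4\,2)$ when $t_{22}\det T\neq0$. We call $T$ \emph{reduced} if $T=\diag(-\beta_2^2,\beta_3^2)$ with $\beta_2,\beta_3$ real and positive. In this case we put
\[ \gamma_T=m(c_T)\in\Sp_6(\R),\qquad c_T=\frac12\begin{pmatrix}2/\beta_2&0&0\\0&1/\beta_2&1/\beta_2\\0&1/\beta_3&-1/\beta_3\end{pmatrix}. \]
On $U_P(\R)$, the character $y\mapsto\chi_T(\gamma_Ty\gamma_T^{-1})$ is $\psi_\infty(u_2+u_3-b_{23})$, which does not depend on $T$.

Choose isotropic $x_2,x_3\in V_{0,\R}$ with $(x_2,x_3)=-1$, and put $y_j=(x_j,Y)$. Let $Y_1$ be the projection of $Y$ to the positive definite space $\langle x_2,x_3\rangle^\perp\subset V_{0,\R}$ of dimension $4$. Then $q(Y)=y_2y_3-Q(Y_1)$. For $g\in\Sp_6(\R)$ we define
\[ W(g)=\int_{y_2,y_3,q>0}\int_{\R^2}(g\varphi_{w(iY)})(e,x_2+u_2e,x_3+u_3e)\prod_{j=2,3}e^{-2\pi i(u_j-iy_j)}\,du\,\frac{dY}{q(Y)^6}. \]
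By Witt's theorem, $W$ depends neither on $V$ nor on the choices made. Its convergence follows from the unfolding in Proposition \ref{PropCoeff}. Put $\Gamma_\C(s)=2(2\pi)^{-s}\Gamma(s)$ and
\[ L_\infty(s)=\Gamma_\C(s)\Gamma_\C(s+1)\Gamma_\C(s+2)\Gamma_\C(s+3). \]

\begin{lemma}\label{LemmaMellin}
For $\mathrm{Re}(s)$ large, we have
\[ \pi^{-s}\Gamma(s)\int_{\R_{>0}^3}a_1^{2s}\,W(m(a_1,a_2,a_3))\,\frac{d^\times a}{(a_1a_2a_3)^2}=2^{-7}L_\infty(s). \]
In particular $W\neq0$.
\end{lemma}

\begin{proof}
We have $(e,w(iY))=1$ and $(x_j+u_je,w(iY))=u_j+iy_j$, and the three vectors are isotropic. For fixed $Y$, the integrand is thus a product of three factors, each containing $a_j^4q^{-2}$. The first one gives
\[ \int_0^\infty a^{2s+4}q^{-2}e^{-\pi a^2/q}\,d^\times a=\tfrac12\pi^{-s-2}\Gamma(s+2)\,q^s. \]
For the other two, put $A=a_j^2/q$, $y=y_j$ and
\[ g_A(\mu)=\int_\R e^{-\pi A(u^2+y^2)}e^{-2\pi i\mu(u-iy)}du=A^{-1/2}e^{-\pi(Ay+\mu)^2/A}. \]
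The integral over $u_j$ contains the extra factor $(u-iy)^2$, so it equals $-g_A''(1)/4\pi^2$. The closed formula for the Bessel function $K_{3/2}$ gives
\[ \int_0^\infty A^2g_A(\mu)\,d^\times A=y^{-2}\Big(\mu+\frac1{2\pi y}\Big)e^{-4\pi\mu y}. \]
The second derivative of this function at $\mu=1$ is $16\pi^2e^{-4\pi y}$. As $d^\times a_j=\frac12d^\times A$, the integral over $u_j$ and $a_j$ is $-2e^{-4\pi y_j}$. We are left with
\[ \int q^se^{-4\pi(y_2+y_3)}dY=4\pi^2\frac{\Gamma(s+1)}{\Gamma(s+3)}\Big(\int_0^\infty y^{s+2}e^{-4\pi y}dy\Big)^2=\frac{4\pi^2\,\Gamma(s+1)\Gamma(s+3)}{(4\pi)^{2s+6}}. \]
The formula follows by multiplying these factors. The exchange of the integrals over $a$ and $Y$ is justified for $\mathrm{Re}(s)$ large, because $\int A^2|g_A''(1)|d^\times A$ is bounded by a constant times $(y+y^{-1})^Ce^{-4\pi y}$ for some $C$.
\end{proof}

\subsection{The coefficients of a theta lift}

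\begin{proposition}\label{PropCoeff}
Let $\Psi=\theta(f,\varphi_f)$ and let $T$ be nondegenerate.
\begin{enumerate}
\item We have $\Psi_T=0$ unless $t_{22}<0$ and $\det T<0$.
\item If $T$ is reduced, there are numbers $a_T(\Psi,g_f)$ such that
\begin{equation}\label{EqCoeff}
\Psi_T(\gamma_Tg_\infty g_f)=a_T(\Psi,g_f)\,W(g_\infty),\qquad g_\infty\in\Sp_6(\R).
\end{equation}
They are algebraic if $f$ is arithmetic and $\varphi_f$ takes values in $\Qbar$.
\end{enumerate}
\end{proposition}

\begin{proof}
The Weil representation preserves $\Qbar$-valued functions, so we may assume $g_f=1$. As $f$ decreases rapidly, the sums and integrals below converge absolutely.

Integration over $n(b)$ keeps the triples $x$ with $Q(x)=0\oplus T$. Those with $x_1=0$ are fixed by $u$, so they disappear on integrating against $\psi(-u_2)$. By Witt's theorem the other triples, if there are any, form a single $\O(V)(\Q)$-orbit. Take a representative $x=(e,x_2,x_3)$ with $x_2,x_3\in V_0$, and let $V_1=\langle x_2,x_3\rangle^\perp\subset V_0$. The inverse of the translation by $v\in V_0$ sends $x$ to $xu$, where $u_j=(x_j,v)$. Therefore
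\[ \Psi_T(g_\infty)=\int_{(\O(V_1)N_V)(\Q)\backslash X_V\times\O(V)(\A_f)}\overline{f(w,h)}\int_{\A^2}(g_\infty\varphi_w\otimes h\varphi_f)(xu)\,\psi(-u_2)\,du. \]
The inner integral transforms under $v\in N_V(\A)$ by $\psi((x_2,v))$. So integration over $N_V(\Q)\backslash N_V(\A)$ selects the term $\lambda=x_2$ of the expansion of $f$. This term is zero unless $t_{22}=Q(x_2)<0$. In that case $\det T<0$, because $V_0$ has signature $(5,1)$. This proves (1).

Let $T$ be reduced. Then $V_1$ is positive definite, so $\O(V_1)(\Q)$ is discrete and cocompact in $\O(V_1)(\A_f)$. The archimedean part of the integrand is invariant under $\O(V_1)(\R)$. Hence $\Psi_T(g_\infty)$ is, up to an algebraic constant, the product of
\begin{equation}\label{EqArchFactor}
\int_{q>0,\ (x_2,Y)>0}\int_{\R^2}(g_\infty\varphi_{w(iY)})(xu)\,e^{-2\pi iu_2-2\pi(x_2,Y)}\,du\,\frac{dY}{q(Y)^6}
\end{equation}
and
\begin{equation}\label{EqFinFactor}
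\int_{\O(V_1)(\Q)N_V(\A_f)\backslash\O(V)(\A_f)}\overline{c(x_2,h)}\int_{\A_f^2}\varphi_f(h^{-1}xu)\,\psi(-u_2)\,du\,dh.
\end{equation}
We have $xc_T=(e/\beta_2,x_2',x_3')$, where $x_2',x_3'$ are isotropic, $(x_2',x_3')=-1$ and $x_2=\beta_2(x_2'+x_3')$. After the substitutions $Y'=\beta_2Y$ and $u'=c_T^{-1}uc_T$, the value of \eqref{EqArchFactor} at $\gamma_Tg_\infty$ becomes an algebraic multiple of $W(g_\infty)$.

It remains to see that \eqref{EqFinFactor} is a finite sum. By the Iwasawa decomposition, we may write $h=(\alpha,h_0)k$, where $\alpha\in\A_f^\times$ is the scalar acting on $e$, $h_0\in\O(V_0)(\A_f)$, and $k$ lies in a compact set. Suppose that the inner integral is nonzero. The support of $\varphi_f$ confines $\alpha^{-1}$ to a compact subset of $\A_f$, and the Fourier transform in $u_2$ does the same for $\alpha$. So $\alpha$ lies in a compact subset of $\A_f^\times$. The pair $h_0^{-1}(x_2,x_3)$ is bounded and its orbit is closed, so $h_0$ lies in a compact set modulo $\O(V_1)(\A_f)$. The integrand of \eqref{EqFinFactor} is thus locally constant with compact support. Its values are algebraic when $f$ and $\varphi_f$ are as in (2).
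\end{proof}

\subsection{Existence of a nonzero coefficient}

Condition (G) also makes sense for representations of $\Sp_6(\A)$.

\begin{proposition}\label{PropExist}
Let $\sigma$ be a tempered cuspidal representation of $\Sp_6(\A)$ with $\sigma_\infty=\sigma^{3,3}$ which satisfies {\rm (G)}. Then $\Psi\mapsto\Psi_T$ is nonzero on $\sigma$ for some reduced $T$.
\end{proposition}

\begin{proof}
We first show that $\sigma$ has a nonzero lift to a split group $\O(r,r)$ with $r\leq5$. Let $V'$ be the anisotropic space of dimension $4$ over $\Q_p$. The $Z$-coinvariants of $\Sc(V'^3)$ are the functions on the locus $x_1=0$, and $N$ acts trivially on them. By (G), $\sigma_p$ is not a quotient of $\Sc(V'^3)$. By \S\ref{SubsecGlobal}(a), it therefore occurs for $\O(5,5)$. The representation $\sigma^{3,3}$ occurs for $\O(4,4)$ by \cite[Theorem 15]{Pa}, hence also for $\O(5,5)$. Moreover $L(2,\sigma,\Std)$ is an absolutely convergent product.

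By \S\ref{SubsecGlobal}(c), our claim can only fail if $\sigma$ lifts to a space of dimension $10$ which is split at all primes but not at infinity. Its signature $(a,b)$ is then $(9,1)$ or $(1,9)$. The $K_\infty$-types in the Fock model have highest weight $\frac{a-b}2(1,1,1)+\mu$, where $\mu$ has at most $a$ positive and at most $b$ negative entries. For the type $(2,2,-4)$ we would have $\mu=(-2,-2,-8)$ or $\mu=(6,6,0)$. Both are excluded, so the claim holds.

Next we show that the constant term along $Z$ is nonzero on $\sigma$. The Weil representation for $\O(r,r)$ can be realized on functions of $r$ vectors of the standard representation of $\Sp_6$. The lift then unfolds to periods of $\sigma$ over the stabilizers $R$ of rational $r$-tuples. Suppose that all constant terms along $Z$ vanish. If the span of the tuple is degenerate, a conjugate of $Z$ is central in $R$, and the period is zero. Otherwise $R$ is a symplectic group, nontrivial because $r\leq5$, whose long root subgroups are conjugate to $Z$. The restriction to $R$ of a form in $\sigma$ has zero constant term along a Borel subgroup. It is orthogonal to the corresponding pseudo-Eisenstein series, hence to the constants. So all periods vanish, which is a contradiction.

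By cuspidality, $\sigma$ now has a nonzero coefficient for a nontrivial character of $N/Z$. After conjugation by $\Sp_4(\Q)$, this character is $\psi(u_2)$. Expanding along $U_P/N$, we find $T$ and $\Psi$ with $\Psi_T\neq0$. In particular, the coefficient of index $0\oplus T$ along the Siegel parabolic is nonzero. A cuspidal representation has no such coefficient of rank zero, and has one of rank one only if it is generic (cf. \cite[\S1.3]{PS}). Since $\sigma^{3,3}$ is not generic (cf. the proof of \cite[Lemma 5.10]{BCLR}), $T$ is nondegenerate. Propositions \ref{PropNorm} and \ref{PropCoeff} give $t_{22}<0$ and $\det T<0$. Finally, the change of basis $x_3\mapsto x_3-(t_{23}/t_{22})x_2$ preserves $\psi(u_2)$ and makes $T$ reduced.
\end{proof}

\subsection{Passage to the similitude group}

Let $\mathcal H$ be the direct sum of the spaces $\sigma_f$, for $\sigma$ as in Proposition \ref{PropExist}. Let $\mathcal A$ be the space of cusp forms $\Psi$ on $\G(\Q)\R_{>0}\backslash\G(\A)$ such that $g\mapsto\Psi(gg_f)$ belongs to $\mathcal H$ for every $g_f\in\G(\A_f)$. The constituents of $\Pi_p|_{\Sp_6(\Q_p)}$ are conjugate under $d(\Q_p^\times)$, so they all satisfy (G). Hence $\Pi_f\subset\mathcal A$. Equation \eqref{EqCoeff} defines $a_T(\Psi,g_f)$ for all $\Psi\in\mathcal A$ and $g_f\in\G(\A_f)$.

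\begin{definition}\label{DefArith}
A form $\Psi$ in $\mathcal H$ or $\mathcal A$ is arithmetic if $a_T(\Psi,g_f)\in\Qbar$ for all reduced $T$ and all $g_f$.
\end{definition}

For $\nu\in\Q^\times$ we have $\Psi_T(g)=\Psi_{\nu T}(d(\nu)g)$. If $\nu>0$, we also have $\gamma_{\nu T}=\nu^{-1/2}d(\nu)\gamma_T$, and therefore
\begin{equation}\label{EqScaling}
a_T(\Psi,g_f)=a_{\nu T}(\Psi,d(\nu)g_f).
\end{equation}
Taking $\nu=-1$ and using Proposition \ref{PropCoeff}(1), we see that for reduced $T$ the function $\Psi_T$ vanishes where the similitude of $g_\infty$ is negative.

\begin{theorem}\label{TheoArith}
The arithmetic forms in $\Pi_f$ are a $\G(\A_f)$-stable $\Qbar$-structure $\Pi_f(\Qbar)$. There is $D\in\Q_{>0}$ such that $a_T$ is nonzero on $\Pi_f$ for $T=\diag(-1,D)$. Let $\sigma$ be a constituent of the restriction of $\Pi$ to $\Sp_6$ with $\sigma_\infty=\sigma^{3,3}$, and let $\eta$ and $f$ be as in Proposition \ref{PropNorm}. Then every nonzero $\Psi\in\Pi_f(\Qbar)$ satisfies
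\[ \|\Psi\|^2\sim\pi^{-10}L(1,\Pi,\Std\otimes\eta)\|f\|^2. \]
\end{theorem}

\begin{proof}
By Proposition \ref{PropExist} and multiplicity one, a form in $\mathcal H$ is determined by its coefficients $a_T$. By Proposition \ref{PropCoeff}, the $\Qbar$-structure $\bigoplus\sigma_f(\Qbar)$ consists of arithmetic forms. It is therefore the set of all arithmetic forms in $\mathcal H$.

We have $\G(\A)=\G(\Q)\R_{>0}\Sp_6(\A)d(\widehat\Z^\times)$. So the map $\Psi\mapsto(\nu\mapsto\Psi(\,\cdot\,d(\nu)))$ identifies $\mathcal A$ with the locally constant functions $\widehat\Z^\times\to\mathcal H$. By \eqref{EqScaling}, the arithmetic forms correspond to the functions with arithmetic values. They are thus a $\Qbar$-structure on the admissible semisimple representation $\mathcal A$, and this structure is $\G(\A_f)$-stable by definition. The isotypic components of $\mathcal A$ are then defined over $\Qbar$, and $\Pi_f$ is one of them by (T). This proves the first assertion. The second follows from \eqref{EqScaling}.

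Conjugation by $d(\Q_{>0})$ permutes the spaces $\sigma_f$ and preserves norms and arithmetic forms. Each orbit defines a $\G(\A_f)$-stable direct summand of $\mathcal A$. By (T), $\Pi_f$ lies in a single summand, which must be that of $\sigma$. Since $\|\Psi\|^2$ is the average of the $\|\Psi(\,\cdot\,d(\nu))\|^2$, the last assertion follows from Proposition \ref{PropNorm}(3).
\end{proof}

\section{The adelic integrals}\label{SecIntegral}

The aim of this section is to evaluate the integral of \cite{GG} and \cite{PS} at $s=1$ for arbitrary algebraic data.

\subsection{The unfolding}

Fix $D\in\Q_{>0}$. Put $T=\diag(-1,D)$, $F=\Q[x]/(x^2-D)$ and $j=0\oplus\left(\begin{smallmatrix}0&D\\1&0\end{smallmatrix}\right)$. The centralizer of $\diag(j,{}^tj)$ in $\G$ is
\[ \H\cong\{(h_1,h_2)\in\GL_2\times\mathrm{Res}_{F/\Q}\GL_2:\det h_1=\det h_2\}. \]
The character $\chi_T$ is trivial on the maximal unipotent subgroup $U_\H=\H\cap U_P$. Up to rational conjugation, $\H$ and $\chi_T$ are the subgroup and the character of \cite{PS} and \cite{BCLR}. The element $\gamma_T$ commutes with the first factor $\SL_2$, and $\gamma_T^{-1}\H(\R)\gamma_T$ is the standard fibre product of three copies of $\GL_2(\R)$. At infinity we use the measure $\prod dx_idy_i/y_i^2$ on the three half planes.

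Let $\Phi=e^{-\pi(x^2+y^2)}\otimes\Phi_f\in\Sc(\A^2)$. Let $E(g,\Phi,s)$ be the Eisenstein series on $\GL_2$ attached to the section
\[ \varepsilon(g,\Phi,s)=|\det g|^s\int_{\A^\times}\Phi((0,t)g)|t|^{2s}d^\times t. \]
It satisfies $E(g,\Phi,s)=E(g,\widehat\Phi,1-s)$, and its residue at $s=1$ is $\widehat\Phi(0)/2$. For $\Psi\in\Pi_f$ we put
\[ I(\Phi,\Psi,s)=\int_{\H(\Q)Z_\G(\A)\backslash\H(\A)}E(h_1,\Phi,s)\Psi(h\gamma_T)\,dh. \]

By \cite[Proposition 7.1]{GG}, for $\mathrm{Re}(s)$ large this is the integral of $\varepsilon(h_1,\Phi,s)\Psi_T(h\gamma_T)$ over $(U_\H Z_\G)(\A)\backslash\H(\A)$. By \cite[Theorem 1.1]{PS}, for almost all $p$, for every linear form $\Lambda$ on $\Pi_p$ transforming by $\chi_T$, and for spherical data $\Phi_p$ and $v$, we have
\begin{equation}\label{EqUnram}
\int_{(U_\H Z_\G)(\Q_p)\backslash\H(\Q_p)}\varepsilon(h_1,\Phi_p,s)\Lambda(hv)\,dh=L(s,\Pi_p,\Spin)\Lambda(v).
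\end{equation}
At infinity only the elements of positive similitude contribute. By \eqref{EqCoeff} and the Iwasawa decomposition, their contribution is the integral of Lemma \ref{LemmaMellin}. So, for a large enough finite set of primes $S$,
\begin{equation}\label{EqFactor}
I(\Phi,\Psi,s)=C\,L_\infty(s)\,L^S(s,\Pi,\Spin)\,J(\varepsilon_S,\Psi,s),
\end{equation}
where $C\in\Qbar^\times$, $\varepsilon_S$ is the component of the section at $S$, and
\[ J(\varepsilon_S,\Psi,s)=\int_{(U_\H Z_\G)(\Q_S)\backslash\H(\Q_S)}\varepsilon_S(h_1,s)\,a_T(\Psi,h)\,dh. \]
The same factorization holds for an arbitrary holomorphic section $\varepsilon_S$.

\subsection{The ramified places}

Fix a prime $p$, and write groups for their $\Q_p$-points. Let $B_1\subset\H$ be the subgroup where $h_1$ is upper triangular. We denote unnormalized compact induction by $\ind$ and twisted coinvariants by subscripts.

\begin{lemma}\label{LemmaLocal}
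There is a $B_1$-stable subspace $\Pi_p^0\subset\Pi_p$, defined over $\Qbar$, with the following properties.
\begin{enumerate}
\item The map $v\mapsto(b\mapsto[bv])$ sends $\Pi_p^0$ onto $\ind_{U_\H Z_\G}^{B_1}(\Pi_p)_{U_P,\chi_T}$.
\item A $B_1$-invariant linear form on $\Pi_p$ which vanishes on $\Pi_p^0$ is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Following \cite{BZ}, we view $(\Pi_p)_Z$ as the compactly supported sections of a $B_1$-equivariant sheaf on the character group of $N/Z$, which is $(F\otimes\Q_p)^2$. The orbits are the origin, the open orbit of $\psi(u_2)$, and two intermediate orbits when $F$ is split at $p$.

The stabilizer of $\psi(u_2)$ is $R=U_\H Z_\G\,d(\Q_p^\times)$. Let $\mathcal X=(\Pi_p)_{N,\psi(u_2)}$ be the stalk, so that $\ind_R^{B_1}\mathcal X\subset(\Pi_p)_Z$. Let $N'$ be the group of the $n(b)$ with $b$ supported in the lower $2\times2$ block. It acts on $\mathcal X$, and we let $\mathcal X^0$ be the kernel of $\mathcal X\to\mathcal X_{N'}$. The group $N'/(N'\cap\H)$ has dimension one, and $d(\Q_p^\times)$ acts simply transitively on its nontrivial characters. So $\mathcal X^0$ maps onto $\ind_{U_\H Z_\G}^R(\Pi_p)_{U_P,\chi_T}$. We let $\Pi_p^0$ be the inverse image of $\ind_R^{B_1}\mathcal X^0$. Then (1) holds.

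For $k=1,2,3$, let $\mathcal J_k$ be the unnormalized Jacquet module of $\Pi_p$ for the parabolic subgroup of $\Sp_6$ with Levi factor $\GL_k\times\Sp_{6-2k}$. Let $t_k(a)$ be the scalar $a$ in $\GL_k$. Since $\Pi_p$ is tempered, Casselman's criterion \cite[Proposition III.2.2]{W} says that every character of $t_k(\Q_p^\times)$ occurring in $\mathcal J_k$ has absolute value $|a|^{e}$, with
\begin{equation}\label{EqCasselman}
e\geq3,\ 5,\ 6\quad\text{for}\quad k=1,\ 2,\ 3\quad\text{respectively.}
\end{equation}

Suppose that $\Pi_p/\Pi_p^0$ has a nonzero invariant form. Then so does the subquotient attached to one of the orbits. The group $(B_1\cap\Sp_6)/Z$ is unimodular and has the same orbits. By Frobenius reciprocity, we get a nonzero form on the stalk which transforms by the modulus character of the stabilizer in this group. There are three cases.
\begin{itemize}
\item At the origin, we get a form on $\mathcal J_1$ with $e=0$.
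\item On the open orbit, we get a form on $\mathcal X_{N'}$, which is a quotient of $\mathcal J_3$. The stabilizer is $t_3(\Q_p^\times)\ltimes U_\H/Z$, so $e=4$.
\item For an intermediate orbit, conjugate $\H$ to the standard subgroup so that the character is $\psi(u_2)$. The form is invariant under the third factor $\SL_2$ and under the unipotent subgroup $Z_2$ of the second factor, and $t_2(a)$ acts on it by $|a|^2$. Let $N_2\supset Z_2$ be the Klingen unipotent radical of the Levi factor $\Sp_4$. We repeat the argument for the action of the third $\SL_2$ on the characters of $N_2/Z_2\cong\Q_p^2$. The origin gives a form on $\mathcal J_2$ with $e=2$. The other orbit gives a form on $\mathcal J_3$ with $e=2+2$.
\end{itemize}
Each case contradicts \eqref{EqCasselman}. This proves (2).
\end{proof}

We call a tensor $\varepsilon_p\otimes v$ \emph{elementary} if $v\in\Pi_p^0$ and $\varepsilon_p$ is the section attached to the characteristic function of $(0,1)+p^n\Z_p^2$, with $n$ large compared to the level of $v$. This section is supported on the product of $B_1$ and a subgroup fixing $v$. By Lemma \ref{LemmaLocal}(1), the integral on the left of \eqref{EqUnram} is then a finite sum of terms $c\,p^{-ks}\Lambda(bv)$, where $c\in\Qbar$, $k\in\Z$ and $b\in B_1$ do not depend on $\Lambda$.

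Moreover, for every $\Qbar$-rational $v'\in\Pi_p$ there is a $\Qbar$-rational elementary tensor whose integral is $\Lambda(v')$ for all $\Lambda$ and all $s$. It suffices to choose $v$ whose image in Lemma \ref{LemmaLocal}(1) has small support around the identity and has a suitable multiple of $[v']$ as its value there (compare \cite[Proposition 5.1]{PS}).

\subsection{The value at \texorpdfstring{$s=1$}{s=1}}

\begin{proposition}\label{PropValue}
The function $J(\varepsilon_S,\Psi,s)$ is holomorphic at $s=1$. Its value there is algebraic if $\Psi$ is arithmetic and $\Phi_f$ takes values in $\Qbar$. It is nonzero for some $D$ and some factorizable data of this kind.
\end{proposition}

\begin{proof}
By \eqref{EqFactor} and Lemma \ref{LemmaL}, $J$ is meromorphic, with at most a simple pole at $s=1$. Let $\mathcal I_p$ be the space of sections at $s=1$. It is induced from the modulus character of $B_1$, so Frobenius reciprocity gives
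\[ (\mathcal I_p\otimes\Pi_p)_{\H(\Q_p)}\cong(\Pi_p)_{B_1}. \]
This isomorphism sends an elementary tensor $\varepsilon_p\otimes v$ to a nonzero multiple of the class of $v$. By Lemma \ref{LemmaLocal}(2), the coinvariants are spanned by elementary tensors. The same is then true over $\Qbar$, and for the tensor product over $p\in S$.

The residue of $J$ at $s=1$ is an $\H(\Q_S)$-invariant form on $\bigotimes_{p\in S}(\mathcal I_p\otimes\Pi_p)$. It vanishes on products of elementary tensors, for which $J$ is entire. So it is zero, and the value at $s=1$ is again an invariant form. On a product of $\Qbar$-rational elementary tensors, this value is a finite $\Qbar$-linear combination of coefficients $a_T$ of arithmetic forms. Hence it is algebraic on all $\Qbar$-rational tensors. This proves the second assertion, because $\varepsilon(\,\cdot\,,\Phi_p,1)$ takes algebraic values when $\Phi_p$ does.

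By Theorem \ref{TheoArith}, there are $D$ and a factorizable arithmetic $\Psi'$ with $a_T(\Psi',1)\neq0$. For a suitable product of elementary tensors, $J$ equals $a_T(\Psi',1)$.
\end{proof}

\section{Archimedean regulators and Beilinson's formula}\label{SecReg}

We can now combine these results with the regulator computation of \cite{BCLR}.

\subsection{The classes}

Let $\Phi_f$ take values in $\Qbar$, with $\Phi_f(0)=0$. There is a modular unit $u(\Phi_f)$, with coefficients in $\Qbar$, such that $\log|u(\Phi_f)|=E(\,\cdot\,,\Phi,0)$. Pulling it back to $\Sh_\H$ and pushing it forward gives a class
\[ \mathrm{Eis}_{\mathcal M}(\Phi_f)\in H^7_{\mathcal M}(\Sh_\G(K),\Qbar(4)) \]
for every small enough level $K$ \cite[\S3.3]{BCLR}. The module $\mathcal E$ is generated by these classes, for all $D$, $\Phi_f$ and $K$, in the direct limit over $K$.

For $\Psi\in\Pi_f^K$, let $\omega_\Psi$ be the harmonic form of type $(3,3)$ attached to the minimal $K_\infty$-type containing $\Psi$. We normalize it by $\omega_\Psi(X_0)=\Psi$, where $X_0$ is the algebraic top multivector of the three standard half planes fixed in \cite[\S5.2]{BCLR}. This is possible by \cite[Lemma 5.4]{BCLR}. The $K_\infty$-type $(2,2,-4)$ occurs once in $\bigwedge^3\mathfrak p^+\otimes\bigwedge^3\mathfrak p^-$ and is defined over $\Qbar$. By Schur orthogonality, $\int\omega_\Psi\wedge\overline\omega_{\Psi'}$ is therefore a fixed nonzero algebraic multiple of the Petersson product of $\Psi$ and $\Psi'$. By \cite[Theorems 5.2 and 5.3]{BCLR}, there is $C'\in\Qbar^\times$ such that
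\begin{equation}\label{EqBCLR}
\langle r_{\mathcal D}(\mathrm{Eis}_{\mathcal M}(\Phi_f)),\omega_\Psi\rangle=\int_{\Sh_\H}\log|u(\Phi_f)|\,\omega_\Psi=C'\,I(\Phi,\Psi,0).
\end{equation}
After multiplication by $\mathrm{vol}(K)$, the pairing does not depend on the level. It thus defines an equivariant map $\mathcal E\to\Pi_f^\vee$. For $\xi$ of level $K$ we put
\begin{equation}\label{DefR}
R(\xi)^2=\sum_\Psi\frac{|\langle r_{\mathcal D}(\xi),\omega_\Psi\rangle|^2}{\big|\int_{\Sh_\G(K)}\omega_\Psi\wedge\overline\omega_\Psi\big|},
\end{equation}
where $\Psi$ runs over an orthogonal basis of $\Pi_f^K$. A change of level multiplies $R(\xi)^2$ by a rational number.

\subsection{The regulator computation}

\begin{theorem}\label{TheoMain}
Assume {\rm (DS)}, {\rm (T)} and {\rm (G)}, and suppose that $L(s,\Pi,\Spin)$ has no pole at $s=1$. Then the image of $\mathcal E$ in $\Pi_f^\vee$ is the $\Qbar$-structure
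\[ \pi^{-10}L(1,\Pi,\Spin)\cdot\Pi_f(\Qbar)^\vee. \]
Every $\xi\in\mathcal E$ with nonzero image satisfies
\[ L(1,\Pi,\Spin)^2\sim\pi^{10}\,L(1,\Pi,\Std\otimes\eta)\,\|f\|^2\,R(\xi)^2. \]
\end{theorem}

\begin{proof}
We have $I(\Phi,\Psi,0)=I(\widehat\Phi,\Psi,1)$. The Fourier transform fixes the Gaussian and preserves $\Qbar$-valued functions on $\A_f^2$, and $L_\infty(1)\sim\pi^{-10}$. By \eqref{EqBCLR}, \eqref{EqFactor} and Proposition \ref{PropValue}, the image of $\mathcal E$ is contained in the stated space. That space is nonzero by Lemma \ref{LemmaL}, and it is an irreducible $\Qbar[\G(\A_f)]$-module. So it suffices to show that the image is nonzero.

Proposition \ref{PropValue} gives factorizable algebraic data with $I(\Phi,\Psi,0)\neq0$, but possibly with $\Phi_f(0)\neq0$. Let $p$ be a large prime at which the data are spherical, with spherical vector $v'$. Replace the data at $p$ by an elementary tensor whose integral is $\Lambda(v')$. We obtain $\Phi'$ and $\Psi'$ with $\Phi'_f(0)=0$, and \eqref{EqUnram} gives
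\[ I(\Phi',\Psi',s)=L(s,\Pi_p,\Spin)^{-1}I(\Phi,\Psi,s). \]
The regulator of $\mathrm{Eis}_{\mathcal M}(\Phi'_f)$ is thus nonzero, unless the Satake parameter of $\Pi_p$ has the eigenvalue $1$ in the Spin representation.

Suppose that this happens for almost all $p$. The standard eigenvalues are $1$ and $\alpha_i^{\pm1}$ for $i=1,2,3$, and the Spin eigenvalues are the $(\alpha_1^{\pm1}\alpha_2^{\pm1}\alpha_3^{\pm1})^{1/2}$. If one of the latter is $1$, they are $1,1$ and the $\alpha_i^{\pm1}$. Hence $L(s,\Pi,\Spin)=\zeta(s)L(s,\Pi,\Std)$. By Lemma \ref{LemmaL} this has a pole at $s=1$, contrary to our hypothesis.

Finally, $L(1,\Pi,\Spin)$ is real, because the Spin eigenvalues are unitary and stable under inversion. Computing \eqref{DefR} in an orthogonal arithmetic basis gives
\begin{equation}\label{EqR}
R(\xi)^2\sim\pi^{-20}L(1,\Pi,\Spin)^2/\|\Psi\|^2
\end{equation}
for any nonzero arithmetic $\Psi$. We conclude by Theorem \ref{TheoArith}.
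\end{proof}

\subsection{Comparison with Beilinson's conjecture}

From now on we assume (St). The $\Pi_f$-isotypic part of the cohomology of $\Sh_\G$ is then interior, lies in degree $6$, and has the form $M\otimes\Pi_f$. The Hodge numbers of $M$ are $1,1,1,2,1,1,1$, and $F_\infty$ has both eigenvalues on $M^{3,3}$ (\cite[Lemma 2.8]{CLR}, \cite[\S4.4]{BCLR}). We have $L(M,s+3)=L(s,\Pi,\Spin)$.

We take coefficients in $\Qbar$. The Betti realization is $M^+\oplus M^-$, with both summands of dimension $4$. Let $e^\pm$ be bases of their determinants. For $k\neq3$, let $\alpha_k\in M^{k,6-k}$ represent a basis of $\mathrm{gr}^kM_{\rm dR}$. Using the Poincar\'e pairing, we define the quadratic period
\[ \Omega_k=(2\pi i)^{-6}\langle\alpha_k,F_\infty\alpha_k\rangle. \]

Let us make the conjecture explicit (cf. \cite{N}). The complexified Deligne cohomology of $M(4)$ is the cokernel of $(2\pi i)^4M^+_\C\to(M_{\rm dR}/F^4)_\C$. This is a line, which we identify with $M^{3,3}\cap M^-_\C$. By Theorem \ref{TheoMain}, the regulator of $\mathcal E$ is $(2\pi i)^3\rho\otimes\Pi_f(\Qbar)$ for some nonzero $\rho$ in this line. The factor $(2\pi i)^3$ accounts for the normalization \eqref{EqBCLR}. Taking $\xi$ with real coefficients, we see that $\langle\rho,\rho\rangle\sim R(\xi)^2$.

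Beilinson's formula for $\mathcal E$ says that, up to $\Qbar^\times$,
\[ (2\pi i)^{16}e^+\wedge(2\pi i)^3\rho\wedge\alpha_4\wedge\alpha_5\wedge\alpha_6 \]
is $L(M,4)$ times a basis of $\det M_{\rm dR}$. By Poincar\'e duality, $(2\pi i)^{24}e^+\wedge e^-$ is such a basis. Writing $\alpha_k^-$ for the projection of $\alpha_k$ to $M^-_\C$, the formula becomes
\[ \rho\wedge\alpha_4^-\wedge\alpha_5^-\wedge\alpha_6^-\sim\pi^5L(1,\Pi,\Spin)\,e^-. \]
The four vectors on the left are orthogonal. Taking Gram determinants gives the equivalent statement
\begin{equation}\label{EqBeilinson}
L(1,\Pi,\Spin)^2\sim\pi^8\,\Omega_6\Omega_5\Omega_4\,R(\xi)^2.
\end{equation}

\begin{corollary}\label{CoroBeilinson}
Assume {\rm (St)} and the hypotheses of Theorem \ref{TheoMain}, and put $\Omega_f=\pi^6\|f\|^2$. Then
\[ L(1,\Pi,\Spin)^2\sim\pi^8\,\Omega_6\,\Omega_f\,R(\xi)^2. \]
In particular, \eqref{EqBeilinson} holds if and only if $\Omega_4\Omega_5\sim\Omega_f$.
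\end{corollary}

\begin{proof}
By the $q$-expansion principle, $\alpha_6$ is represented by $(2\pi i)^6f_{\rm hol}\,dz$, where $f_{\rm hol}$ is a Siegel form of weight $4$ with algebraic Fourier coefficients. So $\Omega_6\sim\pi^6\|f_{\rm hol}\|^2$. We apply Remark \ref{RemHol}, and pass from $\Sp_6$ to $\G$ as in the proof of Theorem \ref{TheoArith}. This gives $\Omega_6\sim\pi^{-4}L(1,\Pi,\Std\otimes\eta)$. The result follows from Theorem \ref{TheoMain}.
\end{proof}

\begin{remark}\label{RemTate}
The number $\Omega_f$ is the quadratic period of the algebraic form $\alpha_f=(2\pi i)^6f\,dz$ on the Shimura variety of $\O(V)$. This form should span the piece of type $(6,0)$ of a motive $M'$ of rank $7$ whose spin representation is $M$, up to twists. Tate's conjecture then predicts a Clifford multiplication $M'\otimes M\to M(-3)$ compatible with all realizations. It would send $\alpha_f\otimes\alpha_2$ to a basis of $\mathrm{gr}^5M_{\rm dR}$, so that $\Omega_5\sim\Omega_f\Omega_2$. Since $\Omega_2\Omega_4\sim1$ by duality, this is the relation in Corollary \ref{CoroBeilinson}. We do not know how to construct this multiplication.
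\end{remark}

\subsection{Representations of type \texorpdfstring{$G_2$}{G2}}

When the Spin $L$-function has a pole, the cycle $\Sh_\H$ studied in \cite{CLR} gives a second expression for the norm of an arithmetic form.

\begin{corollary}\label{CoroG2}
Assume {\rm (DS)}, {\rm (St)} and {\rm (G)}, and suppose that $L(s,\Pi,\Spin)=\zeta(s)L(s,\Pi,\Std)$. Then $\|\Psi\|\sim\pi^{-10}L(1,\Pi,\Std)$ for every nonzero arithmetic $\Psi$. If $\chi$ is an odd quadratic character, the nonzero regulators attached to $\Pi\otimes\chi$ satisfy
\[ R(\xi)\sim\pi\,\frac{L(1,\Pi,\Std\otimes\chi)}{L(1,\Pi,\Std)}. \]
Formula \eqref{EqBeilinson} for $\Pi\otimes\chi$ is equivalent to Deligne's conjecture, up to $\Qbar^\times$, for the value at $s=4$ of the $L$-function of the orthogonal complement of the cycle classes in $M$.
\end{corollary}

\begin{proof}
By (St), the transfer of $\Pi$ to $\GL_7$ is cuspidal. So $L(1,\Pi,\Std)$ and $L(1,\Pi,\Std\otimes\chi)$ are finite and nonzero. Take the residue of \eqref{EqFactor} at $s=1$ and apply Proposition \ref{PropValue}. We find that
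\[ \int_{\Sh_\H}\omega_\Psi\in\pi^{-10}L(1,\Pi,\Std)\,\Qbar \]
for all arithmetic $\Psi$, and that this integral is nonzero for some $D$ and $\Psi$. The $\Pi_f$-component of the class of $\Sh_\H$ is real and of type $(3,3)$. As in \eqref{EqR}, its self-intersection is therefore $\sim\pi^{-20}L(1,\Pi,\Std)^2/\|\Psi\|^2$. This self-intersection is algebraic, because the component is a Betti class with algebraic coefficients. This proves the first assertion.

Twisting by $\chi$ preserves arithmetic forms, their norms, and the $\Omega_k$ up to $\sim$. We have $L(1,\Pi\otimes\chi,\Spin)=L(1,\chi)L(1,\Pi,\Std\otimes\chi)$, and $L(1,\chi)\sim\pi$. So the second assertion follows from \eqref{EqR}.

Formula \eqref{EqBeilinson} for $\Pi\otimes\chi$ now reads $L(1,\Pi,\Std)^2\sim\pi^8\Omega_4\Omega_5\Omega_6$. The complement of the cycle classes has rank $7$ and contains $M^+$. Deligne's conjecture for it says that $\alpha_4^-\wedge\alpha_5^-\wedge\alpha_6^-$ is $\pi^{21-16}L(1,\Pi,\Std)$ times a Betti basis, up to $\Qbar^\times$. Taking Gram determinants gives the same relation.
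\end{proof}

\end{document}
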